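\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
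\newcommand{\dd}{\,\mathrm d}
\newcommand{\ei}{e^{\mathrm i\theta}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title[Vortex patches with fractal boundaries and prescribed holes]
{Uniformly Rotating Vortex Patches with Fractal Boundaries and with Holes of Prescribed Areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every angular velocity $\Om\in(0,1/2)$, we construct a connected open set $D$ such that $\one_D$ is a uniformly rotating solution of the planar Euler equation and $\pa D$ has Hausdorff dimension two. The patch has infinitely many holes, each bounded by an analytic curve. They accumulate on a set of stagnation points which can be given infinite Hausdorff measure for any preassigned gauge larger than area. This is optimal: the boundary of a connected rotating patch with $0<\Om<1/2$ has zero area. We also show that the areas of finitely many holes can be prescribed at will, provided their sum is below a threshold independent of their number. Hence every smooth connected patch whose holes occupy less than an absolute fraction of its area is carried onto a rotating patch by an area-preserving diffeomorphism.

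Both constructions maximize the energy over the shapes of the holes and minimize it over their positions. For the first, a region in rigid rotation is filled step by step with screened holes, which are pressed against one another to keep the patch connected. For the second, a separation argument for Coulomb ground states gives estimates that are uniform in the number and relative sizes of the holes.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Rotating patches and their boundaries}

The vorticity of a planar ideal fluid obeys
\begin{equation}\label{eq:euler}
 \pa_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,
 \qquad \psi=\frac1{2\pi}\log|\cdot|*\omega ,
\end{equation}
and bounded, compactly supported data have a unique global solution \cite{Yud63}. A bounded open set $D\subset\R^2=\mathbb C$ is a \emph{$V$-state} with angular velocity $\Om$ if the solution with datum $\one_D$ is $\one_D(e^{-\mathrm i\Om t}x)$. This amounts to
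\begin{equation}\label{eq:vstate}
 \operatorname{div}\bigl(\one_D\nabla^\perp\Psi_D\bigr)=0,
 \qquad
 \Psi_D(x)=\frac1{2\pi}\int_D\log|x-y|\dd y-\frac\Om2|x|^2 .
\end{equation}
When $\pa D$ consists of finitely many $C^1$ curves, \eqref{eq:vstate} says that $\Psi_D$ is constant on each of them. Deleting a closed null set from $D$ changes its boundary but not the flow. We therefore always require that $D$ contain every open set $O$ with $|O\setminus D|=0$, so that $\pa D$ is determined by the vorticity.

Beyond disks, annuli, and Kirchhoff's ellipses, the first $V$-states were computed by Deem and Zabusky \cite{DZ78} and constructed by Burbea \cite{Bur82}. Doubly connected ones were found in \cite{dHMV16}. Among patches bounded by finitely many Jordan curves, nonradial $V$-states can occur only for $0<\Om<1/2$ \cite{GPSY21,FWZ25}.

A basic question is how irregular the boundary of a $V$-state can be, and the known results all point toward regularity. The boundary is smooth, and indeed analytic, near the disk \cite{HMV13,CCG16}, and it is analytic whenever it is sufficiently regular to begin with \cite{HMW20}. Wang, Zhang, and Zhou \cite{WZZ23} proved that a Lipschitz $V$-state has at most finitely many singular boundary points, all of them right-angled corners. Huang, Tong, and Zheng \cite{HTZ26} recently showed that such corners occur. For steady patches that maximize the energy in a bounded domain, Turkington \cite{Tur83} conjectured that the singular set is finite or has zero length, and Cao, Wang, and Wang \cite{CWW26} have just shown that it is empty.

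\subsection{Holes and the relation to earlier constructions}

A second question is which patches can rotate. The Euler flow moves a smooth patch by area-preserving diffeomorphisms. For a connected patch, the invariants of this action are its area and the areas of its holes. The problem of finding an equilibrium with prescribed invariants goes back to Kelvin and Arnold; see \cite{AK98}.

Until recently, no connected $V$-state with two holes was known. Baroncini, Cantero, Garc\'ia, Hassainia, and Mateu \cite{BCGHM26} placed a polygon of concentrated negative vortices inside a patch. Xue and Zhan \cite{XZ26} then obtained, for every $N\ge2$, a $V$-state with exactly $N$ holes of zero vorticity. Their observation that holes in a Rankine vortex behave like co-rotating patches is our starting point. In their solutions the holes are congruent, lie at the vertices of a regular polygon, and are small in a way that depends on $N$. The underlying desingularization of point vortices \cite{Wan88,Gar21,HW22} starts from a fixed nondegenerate equilibrium and gives no control as $N\to\infty$.

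If connectedness is dropped, irregular $V$-states are easy to write down. Any union of concentric annuli is one. One may also fill a rigidly rotating disk, up to a null set, with disjoint radial vortices of the same mean vorticity. This is the coated-disk assemblage of Hashin and Shtrikman \cite{HS62}; smooth vortices are embedded in a rigid rotation in a similar way in \cite{DN24,EFR25}. In the rotating frame, the pieces of such an assemblage do not interact. In a connected $V$-state, by contrast, $\Psi_D$ is analytic throughout $D$, so the flow near any one hole determines the flow near all the others.

\subsection{Main results}

A \emph{gauge} is a nondecreasing function $h:(0,\infty)\to(0,\infty)$ with $h(0+)=0$, and $\mathcal H^h$ is the associated Hausdorff measure. Our first theorem shows that the regularity theory just described has no counterpart for general connected $V$-states.

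\begin{theorem}\label{thm:main}
Let $\Om\in(0,1/2)$, let $h$ be a gauge with $h(r)/r^2\to\infty$ as $r\downarrow0$, and let $b\in(0,1)$ satisfy
\begin{equation}\label{eq:nonres}
 1-b^{2m}\ne m(1-2\Om)(1-b^2)\qquad\text{for all integers }m\ge1 .
\end{equation}
There is a $V$-state
\[
 D=G\setminus\Bigl(\Sigma\cup\bigcup_{i=1}^\infty\overline{H_i}\Bigr)
\]
with angular velocity $\Om$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sets $G$ and $H_i$ are Jordan domains with real-analytic boundaries. The $\overline{H_i}$ are pairwise disjoint subsets of $G$, and
\[
 |G|=\pi,\qquad \sum_i|H_i|=\pi(1-2\Om)b^2 .
\]
\item The set $\Sigma$ of accumulation points of the holes is a compact subset of $G\setminus\bigcup_i\overline{H_i}$. It is contained in $\pa D$, and $\nabla\Psi_D=0$ on it.
\item The open set $D$ is connected and has infinite perimeter.
\item One has $\mathcal H^h(\Sigma)=\infty$.
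\end{enumerate}
In particular, if $h(r)=r^2\log(1/r)$ for small $r$, then the singular set $\Sigma$ of $\pa D$ has Hausdorff dimension two.
\end{theorem}

Condition \eqref{eq:nonres} excludes at most one value of $b$ for each $m$. The theorem cannot be extended to the gauge $h(r)=r^2$.

\begin{proposition}\label{prop:null}
If $D$ is a connected $V$-state with angular velocity in $(0,1/2)$, then $|\pa D|=0$.
\end{proposition}

Our second theorem concerns finitely many holes. Neither their number nor the ratios of their areas are restricted.

\begin{theorem}\label{thm:areas}
There is $\ka_0>0$ with the following property. Suppose that $0<1-2\Om<\ka_0$ and that $(1-2\Om)^{-1}$ is not an integer. Then there is $\eta=\eta(\Om)>0$ such that, for every $N\ge1$ and all positive numbers $a_1,\dots,a_N$ with
\[
 a_1+\dots+a_N\le\eta,
\]
there is a connected $V$-state $D=G\setminus\bigcup_{i=1}^N\overline{H_i}$ with angular velocity $\Om$, bounded by $N+1$ disjoint analytic Jordan curves, with $|G|=\pi$ and $|H_i|=a_i$ for every $i$.
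\end{theorem}

\begin{corollary}\label{cor:orbit}
There is an absolute constant $\eta_0>0$ with the following property. Let $D_0$ be a bounded connected open set with smooth boundary whose holes have total area at most $\eta_0|D_0|$. Then some area-preserving diffeomorphism of $\R^2$ maps $D_0$ onto a $V$-state.
\end{corollary}

\subsection{Proof strategy and the role of the lake}

Put
\[
 \ka:=1-2\Om\in(0,1).
\]
In the rotating frame, the holes act as positive charges in a uniform background of density $-\ka$. The energy is concave in the shapes of the holes, while the charges repel each other. We therefore maximize over shapes and minimize over positions, in the manner of a saddle-point reduction \cite{Ama79}. No symmetry is imposed, and the positions are never required to be nondegenerate.

For Theorem~\ref{thm:main} we pass through rotating flows with a third vorticity level. Besides finitely many holes, they contain a \emph{lake}: a closed set on which the vorticity equals $2\Om$ and the relative stream function attains its minimum. Any disk in the lake can be replaced, without affecting the rest of the flow, by a round hole coated with unit vorticity. A coated hole is nondegenerate for every $\Om$, but it is not connected to the rest of the patch.

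The main step is to create this connection. We insert many coated holes at once, let their radii vary, and add a small pressure term $-t\sum\log r_j$ to the energy. The coats then overlap slightly. A Pohozaev identity shows that a cluster of new holes which is not attached to the old patch could lower the energy by shrinking. Thus every minimizer is connected. Each step removes a definite part of the lake and leaves a remainder that is evenly spread at an arbitrarily small scale. In the limit the lake has zero area but is as large as we wish in every other gauge.

For Theorem~\ref{thm:areas} there is no lake, and the difficulty is uniformity. The shape of a very small hole is stable only if the field of all the others is small at its own scale, and this is not known in advance. We replace each hole by a charged circle whose deformation cost is globally convex, and we allow the deformation to be switched off at a price. At a minimizer of this model, a version of Lieb's separation argument for Coulomb ground states (see \cite{RS15,LRY19}) shows that the circles are far apart. Harnack's inequality then shows that the fields are small, and the model turns out to be exact.

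\textbf{Organization of the paper.}
Section~\ref{sec:setting} collects the energy identities and the boundary charts. Section~\ref{sec:lake} eliminates the shapes in the presence of a lake, and Section~\ref{sec:fill} carries out the insertion step. Theorem~\ref{thm:main} and Proposition~\ref{prop:null} are proved in Section~\ref{sec:limit}. Section~\ref{sec:areas}, which depends only on Section~\ref{sec:setting} and the appendix, proves Theorem~\ref{thm:areas} and its corollary.

\section{The energy and the boundary charts}\label{sec:setting}

\subsection{Energy identities and coated holes}

We write $B(x,r)$ for an open disk, $B_r=B(0,r)$, and $\D=B_1$. Let $V=\Psi_\D-\Psi_\D(0)$, so that $V=\ka|x|^2/4$ in $\D$. For a compactly supported signed measure $\nu$ of finite logarithmic energy, set
\[
 U^\nu=-\frac1{2\pi}\log|\cdot|*\nu,
 \qquad
 E(\nu)=\int V\dd\nu+\frac12\int U^\nu\dd\nu .
\]
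Up to a constant, $V+U^\nu$ is the relative stream function of the vorticity $\one_\D-\nu$. If $f$ has total mass zero, put $\|f\|_*^2=\int U^f\dd f=\int|\nabla U^f|^2$. Then
\begin{equation}\label{eq:expand}
 E(\nu+f)=E(\nu)+\int(V+U^\nu)\dd f+\frac12\|f\|_*^2 .
\end{equation}
In particular, if $u$ has compact support in $\D$ and bounded Laplacian, then $U^{-\Delta u}=u$ and
\begin{equation}\label{eq:local}
 E(\nu-\Delta u)=E(\nu)+\int u\,(\nu-\ka)+\frac12\int|\nabla u|^2 .
\end{equation}
We shall use repeatedly that potentials converge in $C^1_{\rm loc}$ when their densities are uniformly bounded, are supported in a fixed disk, and converge weakly.

The \emph{coated hole} of center $y$ and radius $r$ has the potential
\[
 v_{y,r}=U^{f},\qquad f=\one_{B(y,r)}-\ka\one_{B(y,r/\sqrt\ka)} .
\]
This radial function is positive in $B(y,r/\sqrt\ka)$ and vanishes elsewhere. Its radial derivative on $\pa B(y,r)$ is $-\Om r$. By scaling,
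\[
 \frac12\int|\nabla v_{y,r}|^2=e_0r^4,\qquad e_0=e_0(\ka)>0 .
\]

\subsection{The area-preserving polar chart}

For $\vp\in L^\infty(\T)$ with $\|\vp\|_\infty\le\eps\le1/8$, let
\[
 z_\vp(\theta)=\sqrt{1+2\vp(\theta)}\,\ei,
 \qquad
 H_\vp=\{\varrho\ei:0\le\varrho<|z_\vp(\theta)|\}.
\]
Then $|H_\vp|=\pi+\int\vp\dd\theta$, and $z_\vp$ takes values in the annulus
\[
 \cA_\eps=\{z:\,1-2\eps\le|z|^2\le1+2\eps\}.
\]
We write $\|\cdot\|_2$ for the norm of $L^2(\T,\mathrm d\theta)$, and $\Pi_m$ for the projection onto the Fourier modes $|k|>m$. For $0\le t<1$, the numbers
\[
 s_m(t)=\frac{1-t^{2m}}{2m},\qquad m\ge1,
\]
decrease strictly to zero as $m$ increases. Suppose that $\nabla w\in L^2(\R^2)$ and that $w$ vanishes either in $B_t$ or outside $B_{1/t}$; for $t=0$ this is no condition. Let $w_m$ be the component of frequency $\pm m$ of the trace $w(\ei)$. Dirichlet's principle and separation of variables give
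\begin{equation}\label{eq:trace}
 \sum_{m\ge1}\frac{\|w_m\|_2^2}{s_m(t)}\le\int_{\R^2}|\nabla w|^2 ,
\end{equation}
with equality for the least-energy extension of a trace of mean zero.

\begin{lemma}\label{lem:layer}
Let $\Theta\in C^1(\cA_\eps)$ satisfy $\pa_\varrho\Theta\le-\beta\varrho$, and let $w\in H^1(\cA_\eps)$. If $\|\vp\|_\infty,\|\vp'\|_\infty\le\eps$ and $\xi=\vp'-\vp$, then
\begin{align}
 \int\Theta\,(\one_{H_{\vp'}}-\one_{H_\vp})
 &\le\int_\T\Theta(z_\vp)\,\xi\dd\theta-\frac\beta2\|\xi\|_2^2,\label{eq:layer1}\\
 \int w\,(\one_{H_{\vp'}}-\one_{H_\vp})
 &\le\int_\T w(\ei)\,\xi\dd\theta+2\sqrt\eps\,\|\xi\|_2\|\nabla w\|_{L^2(\cA_\eps)} .\label{eq:layer2}
\end{align}
\end{lemma}

\begin{proof}
In polar coordinates,
\begin{equation}\label{eq:polar}
 \int f\,(\one_{H_{\vp'}}-\one_{H_\vp})
 =\int_\T\int_{\vp(\theta)}^{\vp'(\theta)}f\bigl(\sqrt{1+2s}\,\ei\bigr)\dd s\dd\theta .
\end{equation}
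For $f=\Theta$, the $s$-derivative of the integrand is at most $-\beta$, which gives \eqref{eq:layer1}. On each radial segment of $\cA_\eps$ one has $\int\mathrm d\varrho/\varrho\le4\eps$, so the oscillation of $w$ there is at most $2\sqrt\eps\,(\int|\pa_\varrho w|^2\varrho\dd\varrho)^{1/2}$. The Cauchy--Schwarz inequality in $\theta$ gives \eqref{eq:layer2}.
\end{proof}

\begin{lemma}\label{lem:force}
Let $\Theta\in C^1(B_2)$ with $\pa_\varrho\Theta\ne0$ on $\cA_\eps$. Suppose that $\|\vp\|_\infty<\eps$ and $\Pi_m[\Theta\circ z_\vp]=0$. Then $\vp\in C^1(\T)$. If moreover $m=1$ and $\int_{H_\vp}\nabla\Theta=0$, then $\Theta$ is constant on $\pa H_\vp$.
\end{lemma}

\begin{proof}
The function $\Theta\circ z_\vp$ is a trigonometric polynomial, and $\Theta$ is strictly monotone on radial segments. The implicit function theorem gives $\vp\in C^1$. If $m=1$, write $\Theta\circ z_\vp=k+\alpha\cdot e$, where $e=(\cos\theta,\sin\theta)$, and put $\varrho=|z_\vp|$. The divergence theorem and an integration by parts give
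\[
 0=\alpha\cdot\int_{H_\vp}\nabla\Theta
 =\int_\T(\alpha\cdot e)\bigl(\varrho\,\alpha\cdot e-\varrho'\,\alpha\cdot e^\perp\bigr)\dd\theta
 =\int_\T\varrho\,(\alpha\cdot e^\perp)^2\dd\theta .
\]
Hence $\alpha=0$.
\end{proof}

\subsection{Free-boundary input}

We use the following classical facts. In the first three, $u\ge0$ solves the obstacle problem $\Delta u=\ka\one_{\{u>0\}}$ in an open set.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $\overline{B(y,s)}$ lies in that set and $u<\ka s^2/4$ on it, then $u(y)=0$ \cite{Caf98}.
\item\label{F2} The free boundary $\pa\{u>0\}$ has zero area \cite{Caf98}.
\item\label{F3} Near a free boundary point at which $\{u=0\}$ has positive density, the free boundary is an analytic arc with $\{u=0\}$ on one side \cite{Caf77,KN77}.
\item\label{F4} If $\Delta\Psi=\ka-\one_{\{\Psi>k\}}$ near a point where $\Psi=k$ and $\nabla\Psi\ne0$, then $\{\Psi=k\}$ is an analytic arc near that point \cite{KNS78,CGK00}.
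\end{enumerate}

\section{Configurations with a lake}\label{sec:lake}

\subsection{Regular configurations}

Fix $\Om$ and $b$ as in Theorem~\ref{thm:main}. We start from the radial vorticity $\one_\D-\ka\one_{B_b}$. Its relative stream function $\Psi^\circ$, normalized to vanish on $B_b$, is positive for $b<|x|\le1$ and has radial derivative
\[
 \beta_0=\frac\ka2(1-b^2)
\]
on the unit circle. Put $\beta_i=\Om$ for $i\ge1$. Since $s_1(b)>\beta_0$, condition \eqref{eq:nonres} gives $m_*\ge1$ with $s_{m_*}(b)>\beta_0>s_{m_*+1}(b)$. Choose $b_1\in(b,1)$ with $s_{m_*}(b_1)>\beta_0$, and write $B_*=B_{b_1}$. The identity
\[
 \frac{s_2(\sqrt\ka)}{\Om}=\frac{1+\ka}2<1
\]
is the reason why no angular velocity has to be excluded. Choose $\gamma\in(0,1)$ with
\begin{equation}\label{eq:gamma}
 \max\Bigl\{\frac{s_{m_*+1}(b)}{\beta_0},\frac{s_2(\sqrt\ka)}\Om\Bigr\}<\gamma^2 .
\end{equation}
Finally, fix $\eps\in(0,1/8)$ so small that $b_1^2<1-2\eps$, $1+2\eps<1/\ka$,
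\begin{equation}\label{eq:eps}
 \gamma_1^2<\gamma,\qquad\text{where }\gamma_1:=\gamma+2\sqrt{\eps/\min\{\beta_0,\Om\}},
\end{equation}
and that $\pa_\varrho\Psi^\circ>\gamma\beta_0\varrho$ and $\pa_\varrho v_{0,1}<-\gamma\Om\varrho$ on $\cA_\eps$. These constants are kept throughout Sections~\ref{sec:lake}--\ref{sec:limit}.

Put $P_0=\Pi_{m_*}$ and $P_i=\Pi_1$ for $i\ge1$. A \emph{configuration} with $N\ge0$ holes is a pair $c=(p,\vp)$, where
\[
 p=(q,x_1,r_1,\dots,x_N,r_N),\qquad \vp=(\vp_0,\dots,\vp_N).
\]
Here $q$ is a real trigonometric polynomial with frequencies $1,\dots,m_*$, while $x_i\in\R^2$, $r_i>0$, and $\vp_i\in P_iL^\infty(\T)$. We require
\[
 \|q+\vp_0\|_\infty<\eps,\qquad \|\vp_i\|_\infty<\eps\quad(i\ge1),\qquad \sum_{i\ge1}r_i^2<\ka b^2,
\]
and that the closed disks $K_i=\overline{B(x_i,\sqrt{1+2\eps}\,r_i)}$ be pairwise disjoint subsets of $B_*$. The configurations form an open subset of a Banach space with norm $|p|+\|\vp\|_\infty$. Set $x_0=0$, $r_0=1$, and
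\begin{gather*}
 G=H_{q+\vp_0},\qquad H_i=x_i+r_iH_{\vp_i},\qquad
 \mu_c=\one_\D-\one_G+\sum_{i\ge1}\one_{H_i},\\
 Z_0=z_{q+\vp_0},\qquad Z_i=x_i+r_iz_{\vp_i}.
\end{gather*}
Thus $|G|=\pi$, $|H_i|=\pi r_i^2$, and $\mu_c\ge0$ in $B_*$. Define
\begin{equation}\label{eq:J}
 J(c)=\min\Bigl\{E(\mu_c+\lambda):\ 0\le\lambda\le\ka\one_{B_*},\ \int(\mu_c+\lambda)=\pi\ka b^2\Bigr\}.
\end{equation}
By weak compactness and strict convexity, there is a unique minimizer $\lambda_c$. Let $\Psi_c$ be $V+U^{\mu_c+\lambda_c}$ minus its minimum over $\overline{B_*}$. The \emph{lake} is the compact set
\[
 L_c=\{x\in\overline{B_*}:\Psi_c(x)=0\}.
\]
By uniqueness, $\Psi_c\in C^1_{\rm loc}$ depends continuously on $\mu_c\in L^1$. By \eqref{eq:expand}, an admissible $\lambda$ is the minimizer as soon as $V+U^{\mu_c+\lambda}$ attains its minimum over $\overline{B_*}$ almost everywhere on $\{\lambda>0\}$.

We call $c$ \emph{regular} if the following conditions hold.
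\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\Psi_c>0$ on $\pa B_*\cup K_1\cup\dots\cup K_N$, and $\lambda_c=\ka\one_{L_c}$.
\item\label{R2} On $\cA_\eps$, the functions $\Theta_0=-\Psi_c$ and $\Theta_i=r_i^{-2}\Psi_c(x_i+r_i\,\cdot)$, $i\ge1$, satisfy $\pa_\varrho\Theta_i<-\gamma\beta_i\varrho$.
\item\label{R3} There is $\gamma'<\gamma$ such that, whenever $\nabla w\in L^2(\R^2)$ and $w=0$ almost everywhere in the interior of $L_c$,
\begin{equation}\label{eq:R3}
 \sum_{i=0}^N\beta_i^{-1}\bigl\|P_i[w(x_i+r_i\ei)]\bigr\|_2^2\le\gamma'^2\int|\nabla w|^2 .
\end{equation}
\end{enumerate}
For regular $c$, the function $\Psi_c$ solves the obstacle problem in $B_*\setminus\bigcup K_i$. Since $|L_c|>0$, the lake has interior points by \ref{F2}.

\begin{lemma}\label{lem:open}
Regularity is an open condition. Moreover, if $c,c'$ are close to a regular configuration $\bar c$, then \eqref{eq:R3} holds, with a uniform $\gamma'<\gamma$, for all $w$ vanishing in the interior of $L_c\cap L_{c'}$.
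\end{lemma}

\begin{proof}
Condition \ref{R2} and the positivity in \ref{R1} are clearly open. The optimality condition for \eqref{eq:J} gives $k\ge0$ such that, almost everywhere in $B_*$, one has $\lambda_c=\ka$ on $\{\Psi_c<k\}$ and $\lambda_c=0$ on $\{\Psi_c>k\}$. Let $d=\min_{\pa B_*}\Psi_{\bar c}$. For $c$ near $\bar c$ we have $k<d/2$. Otherwise $\lambda_c=\ka$ on $B_*\cap\{\Psi_{\bar c}<d/4\}$, a fixed set of area greater than $|L_{\bar c}|$, contrary to the mass constraint. Hence $B_*\cap\{\Psi_c<k\}$ is compactly contained in $B_*$. On this set $\Delta\Psi_c=-\mu_c\le0$, so it is empty and $k=0$. Since $\Delta\Psi_c=0$ almost everywhere on $L_c$, we obtain $\lambda_c=\ka\one_{L_c}$.

Suppose that the last assertion fails. Then there are $c_n,c_n'\to\bar c$ and functions $w_n$, vanishing in the interior of $L_{c_n}\cap L_{c_n'}$ and with $\int|\nabla w_n|^2=1$, for which the lower limit of the left side of \eqref{eq:R3} is at least $\gamma^2$. By \ref{F1}, every compact subset of the interior of $L_{\bar c}$ eventually lies in both lakes. By Poincar\'e's inequality, a subsequence of $w_n$ converges weakly in $H^1_{\rm loc}$, and its limit vanishes in the interior of $L_{\bar c}$. The traces converge strongly in $L^2(\T)$. This contradicts \ref{R3} for $\bar c$.
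\end{proof}

\subsection{Elimination of the shapes}

Let $c,c'$ be regular and put $w=\Psi_{c'}-\Psi_c$. We have $\int\Psi_c\lambda_c=0\le\int\Psi_c\lambda_{c'}$. Applying \eqref{eq:expand} in both directions gives
\begin{equation}\label{eq:two}
 \int\Psi_c(\mu_{c'}-\mu_c)+\frac12\int|\nabla w|^2
 \le J(c')-J(c)
 \le\int\Psi_{c'}(\mu_{c'}-\mu_c)-\frac12\int|\nabla w|^2 .
\end{equation}
We call $c$ \emph{balanced} if $P_i[\Psi_c\circ Z_i]=0$ for $0\le i\le N$. Let $\cM_N$ be the set of regular balanced configurations with $N$ holes.

\begin{proposition}\label{prop:reduce}
Every $\bar c=(\bar p,\bar\vp)\in\cM_N$ has a neighborhood in which $\cM_N$ is the graph of a continuous map $p\mapsto\vp(p)$, defined for all $p$ near $\bar p$. In this neighborhood,
\begin{equation}\label{eq:max}
 J(p,\vp)<J(p,\vp(p))\qquad\text{for }\vp\ne\vp(p).
\end{equation}
In particular, $\cM_N$ is locally compact.
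\end{proposition}

\begin{proof}
\emph{Step 1. Concavity.}
Let $c=(p,\vp)$ and $c'=(p,\vp+\xi)$ be close to $\bar c$. The function $w=\Psi_{c'}-\Psi_c$ vanishes on $L_c\cap L_{c'}$. Put
\[
 X^2=\sum_{i=0}^N\beta_ir_i^4\|\xi_i\|_2^2,\qquad Y^2=\int|\nabla w|^2,\qquad
 \Gamma_c(\xi)=\sum_{i=0}^N\pm r_i^2\int_\T\Psi_c(Z_i)\,\xi_i\dd\theta,
\]
with the minus sign for $i=0$ only. Write $\Psi_{c'}=\Psi_c+w$ on the right side of \eqref{eq:two}, and apply Lemma~\ref{lem:layer} in each of the disjoint annuli $x_i+r_i\cA_\eps$. By \ref{R2} and Lemma~\ref{lem:open},
\begin{equation}\label{eq:concave}
 J(c')-J(c)\le\Gamma_c(\xi)-\frac\gamma2X^2+\gamma_1XY-\frac12Y^2
 \le\Gamma_c(\xi)-\frac{\gamma-\gamma_1^2}2X^2 .
\end{equation}
By \eqref{eq:eps}, $J(p,\cdot)$ is strongly concave in $L^2$. Since $\Gamma_c=0$ for balanced $c$, this proves local uniqueness and \eqref{eq:max}.

\step{Step 2. Existence.}
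Let $\mathcal B$ be a small closed $L^\infty$ ball about $\bar\vp$. For $p$ near $\bar p$, the concave, $L^2$-continuous function $J(p,\cdot)$ has a maximizer $\vp(p)$ on $\mathcal B$. By \eqref{eq:two}, $|J(p,\cdot)-J(\bar p,\cdot)|\le C|p-\bar p|$ on $\mathcal B$. Hence \eqref{eq:concave} gives $\vp(p)\to\bar\vp$ in $L^2$ as $p\to\bar p$, and $\Psi:=\Psi_{(p,\vp(p))}$ converges to $\Psi_{\bar c}$ in $C^1_{\rm loc}$. The left inequality in \eqref{eq:two} shows that $\vp(p)$ also maximizes, on $\mathcal B$, the functional
\begin{equation}\label{eq:frozen}
 \vp\longmapsto\int\Psi\,\mu_{(p,\vp)},
\end{equation}
in which $\Psi$ is held fixed.

By Lemma~\ref{lem:force}, $\bar\vp$ is continuous. Regard $\Psi\in C^1(\overline{B_2})$ and $p$ as parameters in the equations $P_i[\Psi\circ Z_i]=0$ for $\vp_i\in P_iC(\T)$. At $\bar c$, each linearization has the form $\xi\mapsto P_i[a\xi]$, where $a$ is continuous and never zero. It is invertible. Indeed, $P_i[a\xi]=f$ means $\xi=(f+f_0)/a$ with $f_0\in\ker P_i$, and $f_0$ is determined by a finite linear system whose matrix is definite. The implicit function theorem gives a solution $\tilde\vp$ that tends uniformly to $\bar\vp$ as $p\to\bar p$. By \eqref{eq:layer1} and \ref{R2}, $\tilde\vp$ is the only maximizer of \eqref{eq:frozen} on $\mathcal B$. Thus $\vp(p)=\tilde\vp$, so $(p,\vp(p))$ is balanced and $\vp(\cdot)$ is continuous at $\bar p$. Continuity at nearby points follows from the same argument and local uniqueness.
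\end{proof}

\subsection{Minimizing sets}

Given \emph{pressures} $t_1,\dots,t_N\ge0$, define
\begin{equation}\label{eq:F}
 F(c)=J(c)-\sum_{i=1}^N\bigl(e_0r_i^4+t_i\log r_i\bigr),\qquad c\in\cM_N .
\end{equation}
A nonempty compact set $M\subset\cM_N$ is a \emph{minimizing set} if $F$ is constant on $M$ and strictly larger at all other points of some neighborhood of $M$ in $\cM_N$.

\begin{lemma}\label{lem:EL}
If $c$ is a local minimizer of $F$, then $\Psi_c$ is constant on $\pa G$ and on each $\pa H_i$. Its value $k_i$ on $\pa H_i$ satisfies
\begin{equation}\label{eq:ki}
 2\pi r_i^2k_i=4e_0r_i^4+t_i .
\end{equation}
\end{lemma}

\begin{proof}
Write $c=(\bar p,\bar\vp)$ and $c(p)=(p,\vp(p))$. By \eqref{eq:max} and \eqref{eq:two},
\[
 J(c(p))-J(c)\le J(c(p))-J(\bar p,\vp(p))
 \le\int\Psi_{c(p)}\bigl(\mu_{c(p)}-\mu_{(\bar p,\vp(p))}\bigr).
\]
Since $\Psi_{c(p)}\to\Psi_c$ in $C^1_{\rm loc}$ and $\vp(p)\to\bar\vp$, the right side is $\zeta\cdot(p-\bar p)+o(|p-\bar p|)$, where $\zeta$ is the gradient at $\bar p$ of $p\mapsto\int\Psi_c\,\mu_{(p,\bar\vp)}$. By minimality, $\zeta$ equals the gradient of the sum in \eqref{eq:F}.

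The $q$-component of this identity says that $\Psi_c\circ Z_0$ has no frequencies $1,\dots,m_*$, so it is constant. The $x_i$-component says that $\int_{H_i}\nabla\Psi_c=0$, and Lemma~\ref{lem:force} applies. Finally, the $r_i$-component of $\zeta$ is
\[
 r_i^{-1}\int_{H_i}\operatorname{div}\bigl((x-x_i)\Psi_c\bigr)\dd x=2\pi r_ik_i ,
\]
which gives \eqref{eq:ki}.
\end{proof}

\begin{lemma}\label{lem:base}
Let $c^\circ$ be the configuration with $N=0$ and $q=\vp_0=0$. Then $\{c^\circ\}$ is a minimizing set in $\cM_0$.
\end{lemma}

\begin{proof}
We have $\Psi_{c^\circ}=\Psi^\circ$ and $L_{c^\circ}=\overline{B_b}$. Thus $c^\circ$ is balanced, and it is regular by \eqref{eq:trace}, \eqref{eq:gamma}, and the choice of $\eps$. By \eqref{eq:max}, it suffices to show that $J(q,0)>J(c^\circ)$ for small $q\ne0$.

Let $\mu=\one_\D-\one_{H_q}$ and $w=\Psi_{(q,0)}-\Psi^\circ$. Let $u$ be the least-energy function that vanishes in $B_*$ and has trace $-\sum_ms_m(b_1)q_m$ on the unit circle. Since $-\Delta w=\mu$ outside $B_*$,
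\[
 \frac12\int|\nabla w|^2\ge\int u\mu-\frac12\int|\nabla u|^2 .
\]
By \eqref{eq:polar},
\[
 \int\Psi^\circ\mu=-\frac{\beta_0}2\|q\|_2^2+o(|q|^2),\qquad
 \int u\mu=\sum_ms_m(b_1)\|q_m\|_2^2+o(|q|^2).
\]
Using the equality case of \eqref{eq:trace} and the left inequality in \eqref{eq:two}, we find
\[
 J(q,0)-J(c^\circ)\ge\frac12\sum_{m=1}^{m_*}\bigl(s_m(b_1)-\beta_0\bigr)\|q_m\|_2^2+o(|q|^2).
\]
All the coefficients are positive.
\end{proof}

\section{Filling the lake}\label{sec:fill}

\subsection{Optimal packings}

Let $M\subset\cM_N$ be compact and nonempty, and let $A(M)=\max_{c\in M}|L_c|$. An \emph{$n$-packing} over $M$ consists of a configuration $c\in M$ and $n$ disjoint open disks $B^j=B(y_j,\rho_j)\subset L_c$. It is \emph{optimal} if $\prod_j\rho_j$ is maximal among all $n$-packings over $M$. Because $\Psi_c$ depends continuously on $c$, the optimal $n$-packings form a nonempty compact set.

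\begin{lemma}\label{lem:pack}
There is an absolute constant $\vartheta\in(0,1)$ such that every optimal $n$-packing, with $\ell=\max_j\rho_j$, has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho_j\ge\ell/4$ for every $j$, and $\ell\le4/\sqrt n$.
\item If $n$ is large, depending only on $M$, then $\sum_j|B^j|\ge\frac23A(M)$.
\item Every open disk of radius $2\ell$ in $L_c$ meets some $B^j$. It also contains a closed disk of radius $2\vartheta\ell$ that meets no $B^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $\rho_j<\ell/4$, replace $B^j$ and a largest disk by two disks of radius $\ell/2$ inside the latter. This increases the product, which is impossible. Comparing areas then gives $\ell\le4/\sqrt n$.

For (ii), take a lake of area $A(M)$. By \ref{F2}, its interior has the same area. A square grid therefore gives $n$ disjoint equal disks in it, of total area at least $(\pi/4-o(1))A(M)$ as $n\to\infty$. By the inequality of arithmetic and geometric means, an optimal packing has at least this total area.

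A disk of radius $2\ell$ in $L_c$ that met no $B^j$ could replace one of them, which proves the first part of (iii). If the second part failed for every $\vartheta$, we could rescale to $\ell=1$ and pass to a limit. We would obtain finitely many disjoint open disks, with radii in $[1/4,1]$, whose closures cover an open disk of radius $2$. That disk contains an arc of one of the circles. Near a point of the arc which is not a point of tangency, there are uncovered points, a contradiction.
\end{proof}

To an $n$-packing we associate the configuration $c^+$ obtained from $c$ by adding the round holes $B(y_j,\sqrt\ka\rho_j)$, indexed by $N+1,\dots,N+n$. We call a regular configuration \emph{linked} if $G\setminus L_c$ is connected. A minimizing set is \emph{admissible} if it is $\{c^\circ\}$, or if $N\ge1$ and all its elements are linked. Note that $c^\circ$ is linked.

\begin{lemma}\label{lem:plus}
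Let $M$ be admissible and $n\ge2$. For every $n$-packing over $M$, one has $c^+\in\cM_{N+n}$ and
\begin{equation}\label{eq:plus}
 \Psi_{c^+}=\Psi_c+\sum_{i>N}v_{x_i,r_i},\qquad
 L_{c^+}=L_c\setminus\bigcup_jB^j,\qquad
 J(c^+)=J(c)+e_0\sum_{i>N}r_i^4 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\pa B^j\cap\pa L_c$ is finite. For $c=c^\circ$ this is clear, since $n\ge2$. Let $N\ge1$, and suppose that the intersection has an accumulation point. By \ref{F3}, $\pa L_c$ and $\pa B^j$ then share an arc. On that arc, $\Psi_c$ has the same zero Cauchy data as
\[
 \Upsilon(x)=\frac\ka4\bigl(|x-y_j|^2-\rho_j^2\bigr)-\frac{\ka\rho_j^2}2\log\frac{|x-y_j|}{\rho_j}.
\]
The difference $\Psi_c-\Upsilon$ is harmonic in $G\setminus(L_c\cup\bigcup\overline{H_i})$. This set is connected because $c$ is linked, so $\Psi_c=\Upsilon$ there. Outside $B^j$, the function $\Upsilon$ increases strictly with $|x-y_j|$. By Lemma~\ref{lem:EL}, $\pa H_1$ must be a circle about $y_j$. Then $y_j\in H_1\cap L_c$, which is impossible.

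Consequently, near all but finitely many points of $\pa B^j$, the outer side of this circle lies in the interior of $L^+=L_c\setminus\bigcup_jB^j$. In particular $|L^+|>0$, so $c^+$ is a configuration. The density $\ka\one_{L^+}$ satisfies the sufficient condition for minimality stated after \eqref{eq:J}. Together with \eqref{eq:local}, this proves \eqref{eq:plus}. It follows that $c^+$ is balanced and satisfies \ref{R1} and \ref{R2}.

To check \ref{R3}, let $w$ vanish in the interior of $L^+$. Its trace on each $\pa B^j$ is zero. Thus $w=w^0+\sum_jw\one_{B^j}$, where $w\one_{B^j}\in H^1_0(B^j)$ and $w^0$ vanishes in the interior of $L_c$. The Dirichlet integrals of these pieces add. Apply \ref{R3} for $c$ to $w^0$, and apply \eqref{eq:trace} with $t=\sqrt\ka$ to each of the other pieces. By \eqref{eq:gamma}, the sum of these inequalities is \ref{R3} for $c^+$.
\end{proof}

\subsection{Pressing the new holes together}

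The configuration $c^+$ is not linked, since each circle $\pa B^j$ belongs to its lake. The next proposition repairs this by an arbitrarily small perturbation.

\begin{proposition}[Insertion]\label{prop:insert}
Let $M\subset\cM_N$ be admissible for the pressures $t_1,\dots,t_N$. Let $n\ge2$ and $\delta>0$. For all small $t>0$, there is an admissible set $M'\subset\cM_{N+n}$ for the pressures $t_1,\dots,t_N,t,\dots,t$ with the following property. For every $c'\in M'$, some optimal $n$-packing over $M$ satisfies
\begin{equation}\label{eq:close}
 \|c'-c^+\|+\|\Psi_{c'}-\Psi_{c^+}\|_{C(\overline{B_2})}\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cP\subset\cM_{N+n}$ be the set of all $c^+$, and let $\cP^*$ be the compact subset arising from optimal packings. Let $F_M$ be the value of $F$ on $M$, and let $F^t$ be the functional \eqref{eq:F} with the new pressures. Thus
\[
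 F^t=F^0-tQ,\qquad Q=\sum_{i>N}\log r_i .
\]
By \eqref{eq:plus}, $F^0=F_M$ on $\cP$. The maximum $Q^*$ of $Q$ on $\cP$ is attained exactly on $\cP^*$.

\step{Step 1. Packings minimize $F^0$.}
We claim that $F^0\ge F_M$ in a neighborhood of $\cP^*$ in $\cM_{N+n}$, with equality only on $\cP$. Let $c'\in\cM_{N+n}$ be close to $\bar c^{\,+}\in\cP^*$. Let $p$ consist of $q$ and the centers and radii of the first $N$ holes of $c'$. Let $c=(p,\vp(p))\in\cM_N$ be given by Proposition~\ref{prop:reduce} near $\bar c$. Finally, let $c''$ be $c$ together with the round holes $B(x_i,r_i)$, $i>N$, whose centers and radii are those of $c'$. Both $c'$ and $c''$ are close to $\bar c^{\,+}$, so \eqref{eq:max} gives
\[
 J(c')\ge J(c''),\qquad\text{with equality only if }c'=c''.
\]

We now use Onsager's smearing argument \cite{Ons39}. Replace the new holes of $c''$, one at a time, by the densities $\ka\one_{B(x_i,r_i/\sqrt\ka)}$. All the other charges in $B_*$ are nonnegative. By \eqref{eq:local}, each replacement lowers the energy by at least $e_0r_i^4$. Put
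\[
 \tilde\lambda=\lambda_{c''}+\ka\sum_{i>N}\one_{B(x_i,r_i/\sqrt\ka)} .
\]
This density is nonnegative, is supported in $\overline{B_*}$, and has the same mass as $\lambda_c$. By \eqref{eq:expand},
\[
 J(c'')-e_0\sum_{i>N}r_i^4\ge E(\mu_c+\tilde\lambda)\ge J(c)+\frac12\|\tilde\lambda-\lambda_c\|_*^2 .
\]
Hence $F^0(c')\ge F(c)\ge F_M$. Equality forces $c'=c''$, $c\in M$, and $\tilde\lambda=\ka\one_{L_c}$. The last identity implies that the smeared disks are disjoint and contained in $L_c$. Thus $c'\in\cP$, as claimed.

\step{Step 2. The new minimizing set.}
Let $\cU$ be a compact neighborhood of $\cP^*$ in $\cM_{N+n}$ on which Step~1 applies. Let $M'$ be the set of minimizers of $F^t$ on $\cU$. Comparison with $\cP^*$ gives
\[
 0\le F^0(c')-F_M\le t\bigl(Q(c')-Q^*\bigr),\qquad c'\in M'.
\]
As $t\downarrow0$, every limit point of such $c'$ lies in $\cP$ and has $Q\ge Q^*$, so it lies in $\cP^*$. For small $t$, the set $M'$ is therefore contained in the interior of $\cU$. It is a minimizing set, and \eqref{eq:close} holds.

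It remains to prove that its elements are linked. Fix $s\in(e^{-1/4},1)$ close to $1$, and then decrease $t$. By compactness of $\cP^*$, Lemma~\ref{lem:open}, and \eqref{eq:plus}, we may arrange the following for every $c'\in M'$.
\begin{enumerate}[label=(\alph*)]
\item Each of the first $N$ holes is joined to $\pa B_*$ by a path in $\overline{B_*}$ along which $\Psi_{c'}>0$.
\item The disks $B(x_i,sr_i/\sqrt\ka)$, $i>N$, are pairwise disjoint, and $\Psi_{c'}>0$ on them.
\item If $(r_i,\vp_i)$ is replaced by $(sr_i,0)$ for any collection of indices $i>N$, the resulting configuration is regular. If it is balanced, it belongs to $\cU$.
\end{enumerate}

\step{Step 3. The energy of an island.}
Suppose that $c'\in M'$ is not linked. Then $G\setminus L_{c'}$ has a component $O$ other than the one containing $G\setminus B_*$, and $\pa O\subset L_{c'}$. The continuous $W^{1,2}$ functions $\Psi_{c'}$ and $\nabla\Psi_{c'}$ vanish on $\pa O$. Hence $u=\Psi_{c'}\one_O$ belongs to $W^{2,2}(\R^2)$, and
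\[
 -\Delta u=\sum_{i\in I}\one_{H_i}-\ka\one_O,\qquad I=\{i:H_i\subset O\}.
\]
The set $I$ is nonempty by the maximum principle, and by (a) it contains only new holes.

In the plane, $\int(x\cdot\nabla u)\Delta u=0$ for compactly supported $u$. By Lemma~\ref{lem:EL}, $u=k_i$ on $\pa H_i$. Integrating by parts, we obtain
\[
 \ka\int u=\sum_{i\in I}\int_{H_i}(u-k_i).
\]
Together with \eqref{eq:ki}, this gives
\begin{equation}\label{eq:island}
 \frac12\int|\nabla u|^2=\frac12\Bigl(\sum_{i\in I}\int_{H_i}u-\ka\int u\Bigr)
 =\frac12\sum_{i\in I}\pi r_i^2k_i=\sum_{i\in I}\Bigl(e_0r_i^4+\frac t4\Bigr).
\end{equation}

\step{Step 4. Exclusion of islands.}
Let $\tilde c$ be obtained from $c'$ by replacing $H_i$ with $B(x_i,sr_i)$ for $i\in I$. By (b), the coats $B(x_i,sr_i/\sqrt\ka)$, $i\in I$, are disjoint subsets of $O$. Add the rest of $O$ to the lake. The total mass is unchanged, and the resulting stream function is
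\[
 \Psi_{c'}-u+\sum_{i\in I}v_{x_i,sr_i}.
\]
It is nonnegative in $\overline{B_*}$ and vanishes on the enlarged lake, so it equals $\Psi_{\tilde c}$. It is constant on every boundary curve. Thus $\tilde c$ is balanced, and $\tilde c\in\cU$ by (c).

The density $\nu=\mu_{c'}+\lambda_{c'}+\Delta u$ equals $\ka$ on $O$. By \eqref{eq:local},
\[
 J(c')=E(\nu)+\frac12\int|\nabla u|^2,\qquad
 J(\tilde c)=E(\nu)+e_0\sum_{i\in I}(sr_i)^4 .
\]
Using \eqref{eq:island}, we conclude that
\[
 F^t(\tilde c)-F^t(c')=-t\,\#I\,\Bigl(\frac14+\log s\Bigr)<0 .
\]
This contradicts the minimality of $c'$.
\end{proof}

\section{Geometry of the limiting patch}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. Choice of the parameters.}
Start from $M_0=\{c^\circ\}$. Given $M_k\subset\cM_{N_k}$, let $M_{k+1}$ be supplied by Proposition~\ref{prop:insert}, with parameters $n_k$ and $\delta_k$ chosen as follows. Write $A_k=A(M_k)$ and $C_0=64/\vartheta^2$. Let $\ell_k$ denote the largest radius in an optimal $n_k$-packing over $M_k$, and put
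\[
 \tau_0=b/2,\qquad \tau_{k+1}=\vartheta\ell_k .
\]
These numbers depend on the packing. However, for large $n_k$, Lemma~\ref{lem:pack} gives the uniform bounds
\[
 \Bigl(\frac{2A_k}{3\pi n_k}\Bigr)^{1/2}\le\ell_k\le\frac4{\sqrt{n_k}},\qquad
 \sum_j\rho_j\ge\frac{2A_k}{3\pi\ell_k}.
\]
We may therefore choose $n_k$ so large that, for all choices of optimal packings, Lemma~\ref{lem:pack}(ii) applies and
\begin{equation}\label{eq:nk}
 \ell_k\le\frac{\tau_k}4,\qquad \sum_j\rho_j\ge1,\qquad
 h(r)\ge(k+1)C_0^{k+2}r^2\quad\text{for }0<r\le\tau_{k+1}.
\end{equation}

Since $M_k$ is compact and its elements are regular and linked, there is $d_k\in(0,2^{-k})$ with the following property. Let $c\in M_k$ and $\|\hat c-c\|\le d_k$. Then $\hat c$ is a configuration, its radii are at least half those of $c$, and the total areas of their holes differ by at most $2^{-k}$. Moreover, $\Psi_c>d_k$ on $\pa B_*$, on the disks $K_i$ of $\hat c$, and along paths in $\overline{B_*}$ joining these disks to $\pa B_*$. We require
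\[
 \delta_k\le2^{-k-1}\min_{j\le k}d_j,\qquad\text{so that}\qquad\sum_{j\ge k}\delta_j\le d_k .
\]
We impose two further smallness conditions on $\delta_k$. First, $|L_{c^+}|\le A_k/3$, and the area of a lake is determined by the radii of the holes. We can thus ensure that $A_{k+1}\le A_k/2$. Second, by \ref{F1} we can ensure that \eqref{eq:close} implies
\begin{equation}\label{eq:survive}
 \overline{B(y,2\tau_{k+1})}\subset L_{c^+}
 \quad\Longrightarrow\quad
 \overline{B(y,\tau_{k+1})}\subset L_{c'} .
\end{equation}

Call $c\in M_k$ a predecessor of $c'\in M_{k+1}$ if \eqref{eq:close} holds, with $\delta=\delta_k$, for some optimal packing in $L_c$. This relation is closed, and every $c'$ has a predecessor. By compactness, there is a sequence $c_k\in M_k$ in which each term is a predecessor of the next. We fix this sequence and the corresponding packings.

\step{Step 2. Passage to the limit.}
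The outer boundary and each hole converge uniformly in their charts. Call the limits $G$ and $H_i$. For every $k$, the set $G$ and the first $N_k$ limiting holes form a configuration within distance $d_k$ of $c_k$. In particular, the $\overline{H_i}$ are pairwise disjoint. The holes of $c_k$ have total area $\pi\ka b^2-\ka|L_{c_k}|$, and $|L_{c_k}|\to0$. It follows that $\sum_i|H_i|=\pi\ka b^2$ and that
\[
 \one_\D-\mu_{c_k}-\lambda_{c_k}\longrightarrow\omega:=\one_G-\sum_i\one_{H_i}\qquad\text{in }L^1 .
\]
Thus $\Psi_{c_k}$ converges in $C^1_{\rm loc}$ to a relative stream function $\Psi$ of $\omega$, and $\Psi\ge0$ on $\overline{B_*}$. Put $L_\infty=\{x\in\overline{B_*}:\Psi(x)=0\}$.

By \eqref{eq:plus} and \eqref{eq:close}, $\Psi_{c_{k+1}}\ge\Psi_{c_k}-\delta_k$, and hence $\Psi\ge\Psi_{c_k}-d_k$. Therefore $\Psi>0$ on $\pa B_*$, on each $\overline{H_i}$, and along a path from each hole to $\pa B_*$. In particular, $\nabla\Psi=0$ on $L_\infty$. Since $\Delta\Psi\in\{\ka,\ka-1\}$ almost everywhere, $|L_\infty|=0$.

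Let $\Sigma$ be the set of points every neighborhood of which meets infinitely many holes. The limits of the holes inserted into $c_k$ lie within distance $o(1)$ of $L_{c_k}$ as $k\to\infty$. Hence $\Sigma\subset L_\infty$. Define $D$ as in the theorem. It is open, $\one_D=\omega$ almost everywhere, and
\[
 \pa D=\pa G\cup\Sigma\cup\bigcup_i\pa H_i .
\]
Every disk centered on $\pa D$ meets a hole or the exterior of $G$, so $D$ satisfies our normalization.

By Lemma~\ref{lem:EL}, $\Psi$ is constant on $\pa G$ and on each $\pa H_i$. The inequalities \ref{R2} pass to the limit in nonstrict form, so $\nabla\Psi\ne0$ on these curves. They are disjoint from $\Sigma$, and \ref{F4} shows that they are analytic. The vector fields $\one_G\nabla^\perp\Psi$ and $\one_{H_i}\nabla^\perp\Psi$ are divergence-free. Summing them gives \eqref{eq:vstate}. By \eqref{eq:nk}, $\sum_i|H_i|^{1/2}=\infty$, so the isoperimetric inequality shows that $D$ has infinite perimeter.

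\step{Step 3. Connectedness.}
One component of $G\setminus L_\infty$ contains $G\setminus B_*$ and all the holes. On any other component we would have $\Psi>0$ and $\Delta\Psi=\ka$, with zero boundary values. This is impossible, so $G\setminus L_\infty$ is connected. The $\overline{H_i}$ form a locally finite family of disjoint, smoothly bounded closed Jordan domains in this open set. Removing them leaves a connected set. That set is $D\setminus L_\infty$, which is dense in $D$. Hence $D$ is connected.

\step{Step 4. The size of $\Sigma$.}
We construct families $\mathcal Q_k$ of disjoint closed disks of radius $\tau_k$ in $L_{c_k}$, beginning with $\mathcal Q_0=\{\overline{B_{\tau_0}}\}$. Each disk of $\mathcal Q_k$ contains $\lfloor\tau_k/(4\ell_k)\rfloor^2$ disjoint open disks of radius $2\ell_k$. By Lemma~\ref{lem:pack}(iii) and \eqref{eq:survive}, each of these contains a closed disk of radius $\tau_{k+1}$ lying in $L_{c_{k+1}}$. These disks form $\mathcal Q_{k+1}$. Every member of $\mathcal Q_k$ has the same number of descendants, and by \eqref{eq:nk} this number is at least
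\[
 \Bigl(\frac{\tau_k}{8\ell_k}\Bigr)^2=\frac1{C_0}\Bigl(\frac{\tau_k}{\tau_{k+1}}\Bigr)^2 .
\]
Let $\mathcal C=\bigcap_k\bigcup\mathcal Q_k$. Each disk of $\mathcal Q_k$ meets a disk of the $k$-th packing, by Lemma~\ref{lem:pack}(iii). Since $\tau_k\to0$, we have $\mathcal C\subset\Sigma$.

Let $\chi$ be the probability measure on $\mathcal C$ that gives equal mass to all disks of each $\mathcal Q_k$. This mass is at most $C_0^k\tau_k^2/\tau_0^2$. If $k\ge1$ and $\tau_{k+1}\le r<\tau_k$, a disk of radius $r$ meets at most $9r^2/\tau_{k+1}^2$ members of $\mathcal Q_{k+1}$. By \eqref{eq:nk},
\[
 \chi\bigl(\overline{B(x,r)}\bigr)\le\frac{9C_0^{k+1}r^2}{\tau_0^2}\le\frac9{k\tau_0^2}\,h(r).
\]
The last bound therefore holds for all $r<\tau_k$. The mass distribution principle gives $\mathcal H^h(\mathcal C)\ge k\tau_0^2/9$ for every $k$, which proves (iv).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:null}]
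The log-Lipschitz field $\nabla^\perp\Psi_D$ generates a flow of area-preserving homeomorphisms, which preserves $\one_D$ almost everywhere. By our normalization, it preserves $D$, and hence $\pa D$. The critical set of $\Psi_D$ has zero area, because $\Delta\Psi_D$ vanishes almost everywhere on it but takes only the values $1-2\Om$ and $-2\Om$.

Suppose that $|\pa D|>0$. By the Poincar\'e recurrence theorem, there is a recurrent, noncritical point $x$ at which $\pa D$ has density one. Near $x$, the level set of $\Psi_D$ through $x$ is a single arc of the orbit of $x$. The orbit is therefore periodic, and it is a $C^1$ Jordan curve contained in $\pa D$. Since $D$ is connected, it lies on one side of this curve. Then $\pa D$ has density at most $1/2$ at $x$, a contradiction.
\end{proof}

\section{Holes of prescribed areas}\label{sec:areas}

In this section $C$ denotes an absolute constant. The parameters are chosen in the order
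\[
 \eps_1,\quad\Lambda,\quad\tau,\quad T,\quad\ka,\quad R,\quad\eta,
\]
and none of them depends on $N$ or on the individual areas.

\subsection{A convex model for one hole}

For $\Lambda\ge4$, let $\cG$ be the Dirichlet Green operator of $-\Delta$ in $B_\Lambda$, with values extended by zero. Let $\fm$ be the uniform measure of mass $\pi$ on $\pa B_\Lambda$, and set
\[
 \fS=\Bigl\{f\fm:\ |f|\le1,\ \int f\dd\fm=0\Bigr\}.
\]
This set is convex and is compact for $\|\cdot\|_*$. Extending a function from $B_\Lambda$ to the plane by inversion doubles its Dirichlet integral, so
\begin{equation}\label{eq:inversion}
 \Bigl|\int w\dd\sigma\Bigr|\le\sqrt2\,\|\sigma\|_*\|\nabla w\|_{L^2(B_\Lambda)},\qquad\sigma\in\fS-\fS .
\end{equation}
For $\vp\in\Pi_1L^\infty(\T)$ with $\|\vp\|_\infty\le\eps_1$, let $\fm+\sigma_\vp$ be the balayage of $\one_{H_\vp}$ onto $\pa B_\Lambda$. Thus
\begin{equation}\label{eq:balayage}
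 U^{\one_{H_\vp}}=U^{\fm+\sigma_\vp}+\cG\one_{H_\vp}.
\end{equation}
For $g$ harmonic in $B_\Lambda$, write $[g]=\|\nabla g\|_{L^2(B_\Lambda)}$ and
\[
 \Theta_{g,\vp}=g+\frac\ka4|z|^2+\cG\one_{H_\vp}.
\]

\begin{lemma}\label{lem:model}
There are absolute constants $\eps_1,\Lambda,\tau>0$ such that, for all small $\ka$, there is a continuous function $S:\fS\to[0,C]$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $S-6\|\cdot\|_*^2$ is convex and nonnegative, and $S(0)=0$.
\item If $[g]\le\tau$, the only maximizer of $\int g\dd\sigma-S(\sigma)$ on $\fS$ is $\sigma_{\vp_g}$, where $\vp_g\in\Pi_1C(\T)$ satisfies
\[
 \|\vp_g\|_\infty<\eps_1,\qquad \Pi_1[\Theta_{g,\vp_g}\circ z_{\vp_g}]=0,\qquad
 \pa_\varrho\Theta_{g,\vp_g}<0\ \text{ on }\cA_{\eps_1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $B_2$ one has $|\nabla\cG(\one_{H_\vp}-\one_\D)|\le C\sqrt{\eps_1}$, uniformly in $\Lambda\ge4$. Fix $\eps_1$ so small that $(\frac12+2\sqrt{\eps_1})^2\le\frac3{10}$ and $\pa_\varrho\cG\one_{H_\vp}\le-\frac9{20}\varrho$ on $\cA_{\eps_1}$.

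For large $\Lambda$, the formula for the Poisson kernel gives $\sigma_\vp\in\fS$. A harmonic function $g$ has oscillation at most $C[g]/\Lambda$ on $B_2$. By duality, $\|\sigma_{\vp'}-\sigma_\vp\|_*\le C\Lambda^{-1}\|\vp'-\vp\|_2$. Fix $\Lambda$ so large that
\[
 6\|\sigma_{\vp'}-\sigma_\vp\|_*^2\le\frac1{20}\|\vp'-\vp\|_2^2 .
\]

By Lemma~\ref{lem:C1}, the equation $\Pi_1[\Theta_{g,\vp}\circ z_\vp]=0$ is of class $C^1$ in $(\ka,g,\vp)$, with $\vp\in\Pi_1C(\T)$. Its $\vp$-derivative at $(0,0,0)$ is a compact perturbation of $-\frac12\mathrm{Id}$, with the nonzero multipliers $s_m(1/\Lambda)-\frac12$, $m\ge2$. For small $\tau$ and $\ka$, the implicit function theorem gives $\vp_g$, and $\vp_g=0$ when $g=0$. We may also assume that $\pa_\varrho\Theta_{g,\vp_g}\le-\frac25\varrho$ on $\cA_{\eps_1}$. Write $\sigma_g=\sigma_{\vp_g}$, and put
\[
 W(\vp)=\int_{H_\vp}\Bigl(\frac\ka4|z|^2+\frac12\cG\one_{H_\vp}\Bigr).
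\]
Let $\xi=\vp-\vp_g$, $f=\one_{H_\vp}-\one_{H_{\vp_g}}$, and $w=\cG f$. Lemma~\ref{lem:layer}, together with \eqref{eq:trace} for $t=0$, gives
\begin{equation}\label{eq:support}
\begin{aligned}
 W(\vp)-W(\vp_g)+\int g\dd(\sigma_\vp-\sigma_g)
 &=\int(\Theta_{g,\vp_g}+w)f-\frac12\int|\nabla w|^2\\
 &\le\Bigl(-\frac15+\frac3{20}\Bigr)\|\xi\|_2^2
 \le-6\|\sigma_\vp-\sigma_g\|_*^2 .
\end{aligned}
\end{equation}
Define
\[
 S(\sigma)=\sup_{[g]\le\tau}\Bigl\{W(0)-W(\vp_g)+\int g\dd(\sigma-\sigma_g)+6\|\sigma-\sigma_g\|_*^2\Bigr\}.
\]
Then $S-6\|\cdot\|_*^2$ is a supremum of uniformly bounded, uniformly Lipschitz affine functions. By \eqref{eq:support}, $S(\sigma_g)=W(0)-W(\vp_g)$. Hence
\[
 S(\sigma)\ge S(\sigma_g)+\int g\dd(\sigma-\sigma_g)+6\|\sigma-\sigma_g\|_*^2 .
\]
This proves (ii), and the choice $g=0$ completes the proof of (i).
\end{proof}

\subsection{The outer boundary}

\begin{lemma}\label{lem:outer}
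Suppose that $1/\ka$ is not an integer. There is $R\in(0,1/8)$ such that the following holds for small $\eta$. To each finite-energy measure $\mu\ge0$ on $\overline{B_{2R}}$ of mass at most $\eta$, one can associate a number $\widetilde E(\mu)$ and a star-shaped domain $G$ of area $\pi$. The domain depends only on the restriction of $U^\mu$ to $\{1/2\le|z|\le2\}$, and $\pa G$ lies within distance $O(\eta)$ of the unit circle. The function
\[
 \Psi^\mu=V+U^\mu+U^{\one_\D-\one_G}
\]
is constant on $\pa G$ and has positive radial derivative there. If $\mu+f$ is another such measure of the same mass, then
\begin{equation}\label{eq:Etilde}
 \Bigl|\widetilde E(\mu+f)-\widetilde E(\mu)-\int\Psi^\mu\dd f\Bigr|\le\frac35\|f\|_*^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cA=\{1/2\le|z|\le2\}$. For small $u\in C^1(\cA)$, consider
\[
 \Pi_0\bigl[(V+u+U^{\one_\D-\one_{H_\vp}})\circ z_\vp\bigr]=0,\qquad\vp\in\Pi_0C(\T).
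\]
By Lemma~\ref{lem:C1}, the linearization at $(u,\vp)=(0,0)$ is a compact perturbation of $\frac\ka2\mathrm{Id}$, with the nonzero multipliers $\frac\ka2-\frac1{2m}$. There is thus a $C^1$ solution $\vp(u)$. Put $G=H_{\vp(u)}$ and
\[
 \mathcal R(u)=E(\one_\D-\one_G)+\int u\,(\one_\D-\one_G).
\]
By \eqref{eq:expand} and \eqref{eq:polar}, the right side is stationary in $\vp$. Therefore $\mathcal R'(u)\dot u=\int\dot u\,(\one_\D-\one_G)$, and $\mathcal R'$ is Lipschitz near zero, with a constant depending only on $\ka$. Set $\widetilde E(\mu)=E(\mu)+\mathcal R(U^\mu)$.

The potential $U^f$ is harmonic outside $\overline{B_{2R}}$ and vanishes at infinity. Its Fourier expansion gives $\|U^f\|_{C^1(\cA)}\le CR\|f\|_*$. For small $R$, the second-order remainder of $\mathcal R$ is at most $\frac1{10}\|f\|_*^2$. Now \eqref{eq:Etilde} follows from \eqref{eq:expand}.
\end{proof}

\subsection{The min--max problem}

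Let $a_i=\pi r_i^2$ and $\sum a_i\le\eta$, with $\eta$ so small that $\Lambda r_i\le R/8$. For $\sigma\in\fS$, let $m_i[x,\sigma]$ be $r_i^2$ times the image of $\fm+\sigma$ under $z\mapsto x+r_iz$. This is a nonnegative measure of mass $a_i$ on $\pa B(x,\Lambda r_i)$.

A pair $(x,I)$, with $x\in(\overline{B_R})^N$ and $I\subset\{1,\dots,N\}$, is \emph{allowed} if the open disks $B(x_i,\Lambda r_i)$, $i\in I$, are pairwise disjoint. Define
\begin{equation}\label{eq:minmax}
 \Phi(x,I)=\max_\sigma\Bigl\{\widetilde E\Bigl(\sum_im_i[x_i,\sigma_i]\Bigr)-\sum_ir_i^4S(\sigma_i)\Bigr\}+\sum_{i\notin I}r_i^4 .
\end{equation}
The maximum is taken over $\sigma\in\fS^N$ with $\sigma_i=0$ for $i\notin I$. The expression in braces is continuous, and all the sets involved are compact. Hence $\Phi$ has a minimizer $(x,I)$ among the allowed pairs. Fix one, together with a maximizing $\sigma$, and write
\[
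 m_i=m_i[x_i,\sigma_i],\qquad \mu=\sum_im_i,\qquad \Psi=\Psi^\mu,\qquad \Psi^{(i)}=\Psi-U^{m_i}.
\]
Put $\widehat\Psi_i=r_i^{-2}\Psi(x_i+r_i\,\cdot)$. We denote by $\langle f\rangle_i(y)$ the mean of $f$ over the circle $\pa B(y,\Lambda r_i)$.

Let $j\in I$. By \eqref{eq:Etilde} and the convexity of $S$, the measure $\sigma_j$ maximizes $\int\widehat\Psi_j\dd\sigma-S(\sigma)$ on $\fS$. By Lemma~\ref{lem:model}(i),
\begin{equation}\label{eq:opt}
 r_j^4\bigl(S(\sigma_j')-S(\sigma_j)\bigr)\ge\int\Psi\dd f_j+6\|f_j\|_*^2,
 \qquad f_j=m_j[x_j,\sigma_j']-m_j .
\end{equation}
For measures $f_j$ of this form on circles that bound disjoint disks, \eqref{eq:inversion} gives
\begin{equation}\label{eq:orth}
 \Bigl\|\sum_jf_j\Bigr\|_*^2\le2\sum_j\|f_j\|_*^2 .
\end{equation}
Estimates \eqref{eq:Etilde}, \eqref{eq:opt}, and \eqref{eq:orth} apply at every allowed pair, and show in particular that the maximizer in \eqref{eq:minmax} is unique.

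The next lemma says that each circle lies almost at the minimum of the potential created by everything else.

\begin{lemma}\label{lem:move}
For every $i$ and every $y\in\overline{B_R}$,
\begin{equation}\label{eq:move}
 \frac1{a_i}\int\Psi^{(i)}\dd m_i
 \le\langle\Psi^{(i)}\rangle_i(y)+\frac{a_i}{4\pi}\log\Bigl(2+\frac{|y-x_i|}{r_i}\Bigr)+Ca_i .
\end{equation}
\end{lemma}

\begin{proof}
Replace $x_i$ by $y$ and $I$ by $I\setminus\{i\}$. The new pair is allowed; let $\sigma'$ be its maximizer. Put $m_i'=m_i[y,0]$, $\nu=m_i'-m_i$, and $f=\sum_{j\in I\setminus\{i\}}f_j$. By minimality and \eqref{eq:Etilde}, \eqref{eq:opt}, \eqref{eq:orth},
\[
 0\le\int\Psi\dd\nu+\frac35\|\nu+f\|_*^2-3\|f\|_*^2+Cr_i^4
 \le\int\Psi\dd\nu+\frac34\|\nu\|_*^2+Cr_i^4 .
\]
Both $\int U^{m_i}\dd m_i$ and $\int U^{m_i'}\dd m_i'$ equal $-\frac{a_i^2}{2\pi}\log(\Lambda r_i)+O(a_i^2)$. Also,
\[
 \int U^{m_i}\dd m_i'\ge-\frac{a_i^2}{2\pi}\log\bigl(|y-x_i|+2\Lambda r_i\bigr).
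\]
Consequently,
\begin{gather*}
 \int\Psi\dd\nu+\frac12\|\nu\|_*^2\le\int\Psi^{(i)}\dd\nu+Ca_i^2,\\
 \frac14\|\nu\|_*^2\le\frac{a_i^2}{4\pi}\log\Bigl(2+\frac{|y-x_i|}{r_i}\Bigr)+Ca_i^2 .
\end{gather*}
Adding these inequalities and dividing by $a_i$ proves \eqref{eq:move}.
\end{proof}

\begin{proposition}[Uniform separation]\label{prop:sep}
Let $T\ge16\Lambda$. If $\ka$ is small depending on $T$, and $\eta$ is small depending on $\ka$, then
\begin{equation}\label{eq:sep}
 |x_i|\le\frac{3R}4,\qquad |x_i-x_k|>T\max\{r_i,r_k\}\quad(i\ne k).
\end{equation}
Moreover, $u_i=\Psi^{(i)}-\frac\ka4|z-x_i|^2$ is harmonic in $B(x_i,Tr_i/2)$, and
\begin{equation}\label{eq:field}
 |\nabla u_i|\le Cr_i\frac{\log T}T\qquad\text{on }\overline{B(x_i,\Lambda r_i)} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Confinement.}
On $B_{2R}$ we have $\Psi^{(i)}=\frac\ka4|z|^2+U^{\mu-m_i}+O(\eta)$. The middle term is nonnegative there and has integral $O(\eta)$. Averaging \eqref{eq:move} over $y\in B_{R/2}$ gives
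\[
 \frac\ka4|x_i|^2\le\frac{\ka R^2}{16}+o(1)\qquad\text{as }\eta\downarrow0,
\]
uniformly in $N$ and in the areas. This proves the first bound in \eqref{eq:sep}.

\step{Step 2. Separation.}
Suppose that $r_i\le r_k$ and $|x_i-x_k|\le Tr_k$ for some $i\ne k$. Put $\rho=r_k/\sqrt\ka$. We may assume that $4T\sqrt\ka\le1$ and $\rho\le R/4$. Because all the measures $m_j$ are nonnegative, the function
\[
 f=\Psi^{(i)}-U^{m_k}-\frac\ka4|z-x_k|^2
\]
is continuous and superharmonic in $B_{2R}$. Its circular mean $\langle f\rangle_i$ is superharmonic and does not exceed $f$. By the minimum principle, there is $y\in\pa B(x_k,\rho)$ such that $\langle f\rangle_i(y)\le f$ throughout $B(x_k,\rho)$, and in particular on the support of $m_i$.

Points in the supports of $m_i$ and $m_k$ are at most $2Tr_k$ apart. The circle $\pa B(y,\Lambda r_i)$ is at distance at least $\rho/2$ from the support of $m_k$, and it lies in $B(x_k,2\rho)$. Therefore
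\[
 \frac1{a_i}\int\Psi^{(i)}\dd m_i-\langle\Psi^{(i)}\rangle_i(y)
 \ge\frac{a_k}{2\pi}\log\frac1{4T\sqrt\ka}-r_k^2 .
\]
On the other hand, $a_i\log(4r_k/r_i)\le Ca_k$, so \eqref{eq:move} bounds the left side by
\[
 \frac{a_i}{4\pi}\log\frac{4\rho}{r_i}+Ca_i\le\frac{a_k}{4\pi}\log\frac1{\sqrt\ka}+Ca_k .
\]
The two bounds are incompatible when $\ka$ is small in terms of $T$.

\step{Step 3. The field at each circle.}
By \eqref{eq:sep}, no other circle meets $B(x_i,Tr_i/2)$, so $u_i$ is harmonic there. Let $y$ minimize $u_i$ on $\overline{B(x_i,Tr_i/4)}$. Since $\ka T^2\le1$, inequality \eqref{eq:move} gives
\[
 \frac1{a_i}\int\bigl(u_i-u_i(y)\bigr)\dd m_i\le Cr_i^2\log T .
\]
By Harnack's inequality, $0\le u_i-u_i(y)\le Cr_i^2\log T$ on $B(x_i,Tr_i/8)$. The interior gradient estimate proves \eqref{eq:field}.
\end{proof}

\subsection{Reconstruction of the patch}

\begin{proof}[Proof of Theorem~\ref{thm:areas}]
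We apply Proposition~\ref{prop:sep} with a large absolute constant $T$. This determines $\ka_0$.

\step{Step 1. No deformation is switched off.}
Suppose that $i\notin I$. By \eqref{eq:sep}, the pair $(x,I\cup\{i\})$ is allowed; let $\sigma'$ be its maximizer. Use \eqref{eq:opt} for $j\in I$, and use $S(\sigma_i')\ge6\|\sigma_i'\|_*^2$ for the index $i$. With \eqref{eq:Etilde} and \eqref{eq:orth}, we obtain
\[
 \Phi(x,I\cup\{i\})-\Phi(x,I)\le r_i^4\Bigl(\int\widehat\Psi_i\dd\sigma_i'-1\Bigr).
\]
Since $\sigma_i=0$, the oscillation of $\widehat\Psi_i$ on $\pa B_\Lambda$ is at most $C\log T/T$, by \eqref{eq:field}. The right side is thus negative for large $T$, contrary to minimality. Hence $I=\{1,\dots,N\}$.

\step{Step 2. Each circle comes from a hole.}
In $B_\Lambda$, the function
\[
 g_i=\widehat\Psi_i-\frac\ka4|z|^2=r_i^{-2}u_i(x_i+r_i\,\cdot)+U^{\sigma_i}+\text{const}
\]
is harmonic, and $\sigma_i$ maximizes $\int g_i\dd\sigma-S(\sigma)$. Comparison with $\sigma=0$ gives
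\[
 6\|\sigma_i\|_*^2\le S(\sigma_i)\le\int g_i\dd\sigma_i\le C\frac{\log T}T+\|\sigma_i\|_*^2 .
\]
Thus $[g_i]\le C\log T/T+\|\sigma_i\|_*\le\tau$ for large $T$. By Lemma~\ref{lem:model}(ii), $\sigma_i=\sigma_{\vp_i}$ with $\vp_i=\vp_{g_i}$.

Set $H_i=x_i+r_iH_{\vp_i}$, so that $|H_i|=a_i$. Let $G$ be the domain associated with $\mu$ by Lemma~\ref{lem:outer}, and let $D=G\setminus\bigcup_i\overline{H_i}$. Normalize $\Psi_D$ by adding a constant. By \eqref{eq:balayage}, $\Psi_D=\Psi$ outside the disks $B(x_i,\Lambda r_i)$, so $\Psi_D$ is constant on $\pa G$. Inside the $i$-th disk,
\[
 r_i^{-2}\Psi_D(x_i+r_i\,\cdot)=\Theta_{g_i,\vp_i}.
\]

\step{Step 3. The forces vanish.}
By \eqref{eq:sep}, the pair $(x',I)$ is allowed for all $x'$ near $x$. Its maximizer $\sigma'$ tends to $\sigma$ as $x'\to x$, by compactness and uniqueness. Moreover,
\[
 0\le\Phi(x',I)-\Phi(x,I)
 \le\widetilde E\Bigl(\sum_jm_j[x_j',\sigma_j']\Bigr)-\widetilde E\Bigl(\sum_jm_j[x_j,\sigma_j']\Bigr).
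\]
The circles are disjoint, and their self-energies are invariant under translation. The right side is therefore
\[
 \sum_i(x_i'-x_i)\cdot\int\nabla\Psi^{(i)}\dd m_i+o(|x'-x|),
\]
and each of these integrals must vanish. The components of $\nabla\Psi^{(i)}$ are harmonic near $\overline{B(x_i,\Lambda r_i)}$, where $\Psi^{(i)}=\Psi_D-U^{\one_{H_i}}$. Since $m_i$ is the balayage of $\one_{H_i}$, and $\int_{H_i}\nabla U^{\one_{H_i}}=0$ by antisymmetry, we get
\[
 \int_{H_i}\nabla\Psi_D=\int\nabla\Psi^{(i)}\dd m_i=0 .
\]
By Lemma~\ref{lem:model}(ii) and Lemma~\ref{lem:force}, $\Psi_D$ is constant on $\pa H_i$. Thus $D$ is a $V$-state, and its boundary curves are analytic by \ref{F4}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbit}]
Fix one value of $\Om$ allowed in Theorem~\ref{thm:areas}, and put $\eta_0=\eta(\Om)/\pi$. Dilates of $V$-states are $V$-states. Hence there is a $V$-state $D$ with the same area and the same hole areas as $D_0$; if there are no holes, take a disk. Choose a compactly supported diffeomorphism $\phi$ of $\R^2$ that maps $D_0$ onto $D$ and matches holes of equal area. Then $\phi^*(\mathrm dx)-\mathrm dx=\mathrm d\alpha$ for a compactly supported one-form $\alpha$, where $\mathrm dx$ is the area form. By Stokes' theorem, $\alpha$ has zero integral over each component of $\pa D_0$. After subtracting an exact form, we may assume that $\alpha$ annihilates the tangents to $\pa D_0$. Moser's vector field \cite{Mos65} is then tangent to $\pa D_0$. Composing $\phi$ with its time-one map gives the required diffeomorphism.
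\end{proof}

\begin{remark}
Three questions remain open. First, we do not know whether Corollary~\ref{cor:orbit} holds with no restriction on the area of the holes. Theorem~\ref{thm:main} reaches area fractions arbitrarily close to one, but only with infinitely many holes whose individual areas are not prescribed. Second, our argument shows that $\Sigma$ does not disconnect the patch, but not that $\Sigma$ is totally disconnected. Third, the solutions are obtained as saddle points of the energy, and the construction gives no information on their dynamical stability.
\end{remark}

\appendix

\section{Differentiability in the space of continuous shapes}

\begin{lemma}\label{lem:C1}
Let $\cA=\{1/2\le|z|\le2\}$. The map
\[
 (u,\vp)\longmapsto\bigl(u+U^{\one_{H_\vp}}\bigr)\circ z_\vp
\]
is of class $C^1$ from $C^1(\cA)\times\{\vp\in C(\T):\|\vp\|_\infty<1/8\}$ to $C(\T)$. Its derivative in $\vp$ is
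\[
 \xi\longmapsto\frac{\pa_\varrho(u+U^{\one_{H_\vp}})}{\varrho}(z_\vp)\,\xi
 -\frac1{2\pi}\int_\T\log|z_\vp(\cdot)-z_\vp(\theta')|\,\xi(\theta')\dd\theta' .
\]
The integral term is compact. At $\vp=0$, it multiplies the modes of frequency $m\ge1$ by $s_m(0)$. The same statements hold with $\cG\one_{H_\vp}$ in place of $U^{\one_{H_\vp}}$, with the Green kernel and the multipliers $s_m(1/\Lambda)$.
\end{lemma}

\begin{proof}
For two shapes $\vp^1,\vp^2$, let $\mathcal K(\vp^1,\vp^2)$ be the operator on $C(\T)$ with kernel $-\frac1{2\pi}\log|z_{\vp^1}(\theta)-z_{\vp^2}(\theta')|$. Since
\[
 \tfrac12|\ei-e^{\mathrm i\theta'}|\le|z_{\vp^1}(\theta)-z_{\vp^2}(\theta')|\le3,
\]
a small neighborhood of the diagonal contributes uniformly little to the operator norm. Away from the diagonal, the kernel is continuous and depends continuously on the shapes. Hence $\mathcal K$ is compact and is continuous in operator norm. By \eqref{eq:polar}, the increment of our map from $\vp$ to $\vp+\xi$ is
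\[
 \bigl(u+U^{\one_{H_\vp}}\bigr)(z_{\vp+\xi})-\bigl(u+U^{\one_{H_\vp}}\bigr)(z_\vp)
 +\int_0^1\mathcal K(\vp+\xi,\vp+s\xi)\,\xi\dd s .
\]
The function $u+U^{\one_{H_\vp}}\in C^1(\cA)$ depends continuously on $(u,\vp)$. This gives the formula for the derivative in $\vp$ and its continuity. The derivative in $u$ is $\dot u\mapsto\dot u\circ z_\vp$, which is Lipschitz in $\vp$ in operator norm. The multipliers are found by separation of variables. Finally, the Green kernel of $B_\Lambda$ differs from the logarithmic kernel by a smooth function on $\overline{B_2}\times\overline{B_2}$.
\end{proof}

\end{document}
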